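\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Meq}{\mathcal{M}^{\mathrm{eq}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Hom}{Hom}

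\title{Stability, the Ramsey Property, and the Atomless Boolean Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable structure is $\omega$-stable and $\aleph_0$-categorical if and only if it is stable and interpretable in the naturally ordered countable atomless Boolean algebra. It follows that every $\omega$-stable $\aleph_0$-categorical structure, and in particular every totally categorical structure, has finite Ramsey degrees, an $\aleph_0$-categorical expansion with the Ramsey property, and an automorphism group with metrizable universal minimal flow. We also show that a smoothly approximable structure has finite Ramsey degrees exactly when it is stable.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks which model-theoretic hypotheses force a structure to satisfy a Ramsey theorem. An $\aleph_0$-categorical structure $\M$ has \emph{finite Ramsey degrees} if for every $n$ there is a number $d$ such that, however $\M^n$ is finitely colored, every finite subset of $\M$ has a conjugate whose $n$-tuples take at most $d$ colors. For a pure set this is Ramsey's theorem. For a vector space over a finite field it follows from the Graham--Leeb--Rothschild theorem \cite{glr72}. Through the Kechris--Pestov--Todor\v{c}evi\'c correspondence \cite{kpt05}, the property is equivalent to the existence of an $\aleph_0$-categorical expansion with the Ramsey property, and to metrizability of the universal minimal flow of $\Aut(\M)$.

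Bodirsky, Pinsker and Tsankov \cite{bpt13} asked whether every $\aleph_0$-categorical structure has such an expansion. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{ehn19} showed that a sparse graph with all degrees infinite never does. Hrushovski's stable $\aleph_0$-categorical pseudoplane is such a graph, so stability is not enough. Recently Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{bhjn26} showed that the symplectic space over $\F_2$ has infinite Ramsey degrees, so smooth approximability is not enough either.

The intersection of these two classes consists of the $\omega$-stable $\aleph_0$-categorical structures. These include the totally categorical structures, and their analysis by Zilber and by Cherlin, Harrington and Lachlan \cite{chl85} was the origin of geometric stability theory. They are assembled from pure sets and from projective and affine spaces over finite fields. When only pure sets occur, Lachlan \cite{la87} proved that the structure is interpretable in $(\Q,<)$, and finiteness of the Ramsey degrees follows. To our knowledge the general case has remained open. The difficulty lies in the affine spaces, which may be tied to one another by non-split extensions, as they are in $(\Z/4\Z)^{(\omega)}$ (see \cite{az91}). Metrizability of the universal minimal flow is preserved by group extensions \cite{jz19}, but this does not help here: the kernel of an affine cover has an infinite discrete quotient, so its own universal minimal flow is not metrizable.

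Our starting point is the work of Barto\v{s}ov\'a and Scow \cite{bs22}. They exhibit the random graph and the random hypergraphs as semi-retracts of the countable atomless Boolean algebra, and so bound their Ramsey degrees by means of the Graham--Rothschild theorem \cite{gr71}. They also compare this kind of transfer with transfer along interpretations. We show that the same algebra, with its natural order, accounts for the whole $\omega$-stable class. Write $\B$ for the ordered algebra. Our main result, Theorem \ref{main}, says that for a countable structure $\M$ the following statements are equivalent:
\begin{equation}\label{one}
\text{$\M$ is $\omega$-stable and $\aleph_0$-categorical.}
\end{equation}
\begin{equation}\label{two}
\text{$\M$ is stable and is interpretable in $\B$.}
\end{equation}
Every structure satisfying \eqref{one} therefore has finite Ramsey degrees (Corollary \ref{ramsey}). Among smoothly approximable structures, no others do (Theorem \ref{dichotomy}).

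The main new step uses Ramsey theory to split affine covers. We realize each vector space as the space of continuous functions from the Stone space of $\B$ to a finite field. A pointed form of the Graham--Rothschild theorem implies that this space is an injective $\Aut(\B)$-module. Injectivity lets us choose origins in all the affine spaces at once, in such a way that the relations among the origins are definable in $\B$.

Section \ref{prelim} fixes notation and states the results we quote. Section \ref{splitting} proves the splitting theorem, and uses no stability theory. Section \ref{interpreting} proves that \eqref{one} implies \eqref{two}, and Section \ref{converse} proves the converse. Section \ref{forms} extends the obstruction of \cite{bhjn26} to forms over every finite field and deduces the dichotomy. Section \ref{conclusion} contains two questions.

\section{Preliminaries}\label{prelim}

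Unless they are called finite, structures are countably infinite. Signatures are countable, and $k=\{0,\ldots,k-1\}$. The operators $\acl$ and $\dcl$ are taken in $\Meq$, and we treat finite tuples as elements of $\Meq$. A permutation of a subset of $\Meq$ is \emph{elementary over $S$} if its union with the identity on $S$ is an elementary map. When $\M$ is $\aleph_0$-categorical, a relation on finitely many sorts is $a$-definable exactly when it is $\Aut(\M/a)$-invariant.

A Polish group is \emph{non-archimedean} if it is isomorphic to a closed subgroup of $\Sym(\omega)$. We use freely that a continuous surjective homomorphism of Polish groups is open. An \emph{$H$-set} is a countable set on which $H$ acts with open stabilizers. An \emph{$H$-module} is a vector space that is an $H$-set under a linear action. The stabilizer of $a$ is $H_a$.

\subsection{Ramsey degrees and extreme amenability}

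\begin{dfn}\label{degrees}
An $\aleph_0$-categorical structure $\M$ has \emph{finite Ramsey degrees} if for every $n$ there is $d$ such that for every finite coloring $c$ of $\M^n$ and every finite $S\subseteq\M$, there is $g\in\Aut(\M)$ with $|c((gS)^n)|\le d$.
\end{dfn}

This says that the age of the expansion of $\M$ by all $0$-definable relations has finite Ramsey degrees for embeddings. It implies the same for $\age(\M)$ in the original signature, with or without function symbols. By the \emph{Ramsey property} (RP) we mean the Ramsey property for embeddings. A topological group is \emph{extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. The limit of a Fra\"iss\'e class of finite structures has an extremely amenable automorphism group if and only if the class has RP \cite{kpt05}.

\begin{thm}[\cite{kpt05,nvt13,zu16}]\label{kpt}
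For an $\aleph_0$-categorical structure $\M$ the following are equivalent.
\begin{enumerate}
\item $\M$ has finite Ramsey degrees.
\item $\M$ has an $\aleph_0$-categorical expansion whose automorphism group is extremely amenable.
\item The universal minimal flow of $\Aut(\M)$ is metrizable.
\end{enumerate}
\end{thm}

\subsection{The ordered Boolean algebra}

A finite Boolean algebra is \emph{naturally ordered} if it carries the antilexicographic order induced by an ordering of its atoms. Let $\B$ be the Fra\"iss\'e limit of these algebras. Throughout, $H=\Aut(\B)$ and $X$ is the Stone space of $\B$.

A surjection $w:n\to k$ is \emph{rigid} if the first occurrences of $0,\ldots,k-1$ come in this order. We also view $w$ as a word of length $n$. If atoms are listed in decreasing order, embeddings of the algebra with $k$ atoms into the algebra with $n$ atoms correspond to rigid surjections $n\to k$. The Graham--Rothschild theorem \cite{gr71} says that for all $k,m,r$ there is $n$ such that, for every $r$-coloring of the rigid surjections $n\to k$, some rigid $g:n\to m$ makes all composites $e\circ g$ with $e:m\to k$ rigid the same color. Thus $H$ is extremely amenable \cite{kpt05}.

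\begin{obs}\label{connected}
An open subgroup $U$ of $H$ has no proper open subgroup $U'$ of finite index. Indeed, $H$ fixes a point of the compact space of linear orders on $H/U'$, so $U$ acts trivially on the finite set $U/U'$.
\end{obs}

An \emph{interpretation} of $\M$ in $\B$ is a surjection from a $0$-definable subset of some $\B^k$ onto $\M$ under which all $0$-definable relations of $\M$, including equality, have $0$-definable preimages. An $H$-set with finitely many orbits is a finite union of quotients of orbits of tuples from $\B$. Hence a product of two such sets again has finitely many orbits, and we have the following criterion.

\begin{prop}[\cite{az86}]\label{az}
A structure $\M$ is interpretable in $\B$ if and only if $H$ has an action on $\M$ by automorphisms with open stabilizers and finitely many orbits.
\end{prop}

\subsection{Geometries}\label{geom}

In this subsection $\M$ is $\omega$-stable and $\aleph_0$-categorical. A \emph{geometry over $a$} is a strictly minimal set over $a$: an $a$-definable strongly minimal subset $J$ of $\Meq$ whose only $a$-definable equivalence relations are the two trivial ones. Let $\Gamma(J)$ be the group of permutations of $J$ that are elementary over $\acl(a)$.

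Two strongly minimal sets $J,J'$ are \emph{nonorthogonal} if, over some set $C$ containing their parameters, a point of $J\setminus\acl(C)$ is interalgebraic with a point of $J'$. This is an equivalence relation. We use the following classical results. See \cite{chl85}, \cite[Chapter 2]{pi96} and \cite[Chapter 2]{ch03}.

\begin{thm}[Zilber; Cherlin--Harrington--Lachlan]\label{chl}\
\begin{enumerate}
\item Every type has finite $U$-rank. If $m\notin\acl(e)$, there are $a$ with $\acl(a)=\acl(e)$ and a geometry over $a$ that meets $\acl(em)$.
\item A geometry $J$ over $a$ is of one of three kinds, where $V$ denotes an infinite-dimensional vector space over a finite field:
\begin{itemize}
\item \emph{degenerate}, with $\Gamma(J)=\Sym(J)$;
\item \emph{projective}, with $J=\PP(V)$ and $\Gamma(J)=\PGL(V)$;
\item \emph{affine}, with $J$ an affine space over $V$ and $\Gamma(J)=\AGL(V)$.
\end{itemize}
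In $J$, algebraic closure over $a$ is the corresponding span. In the affine case, the group $V$ and its action are $a$-definable, and $\PP(V)$ is a projective geometry over $a$. Geometries of the first two kinds are called \emph{modular}.
\item Let $J$ be a modular geometry over $a\in\acl(S)$, and suppose that $J\cap\acl(S)$ is finite. Then every element of $\Gamma(J)$ that fixes $J\cap\acl(S)$ pointwise is elementary over $\acl(S)$.
\item If $J$ and $J'$ are nonorthogonal modular geometries over the same $a$, then interalgebraicity over $a$ is a bijection between them.
\end{enumerate}
\end{thm}

Item (3) combines stable embeddedness and weak elimination of imaginaries for modular geometries with the fact that the pointwise stabilizers in question have no proper open subgroups of finite index.

\begin{obs}\label{orth}
Let $J$ be a geometry, and let $T$ be a union of geometries orthogonal to $J$, with all parameters in $\acl(S)$. Then $J\cap\acl(S\cup T)=J\cap\acl(S)$. To see this, adjoin points of $T$ one at a time.
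\end{obs}

We include a proof of the following standard lemma.

\begin{lem}\label{extend}
Let $s\subseteq N\subseteq\Meq$, where $s$ is finite and $N$ is $\Aut(\M/s)$-invariant. Every elementary permutation of $N$ extends to an automorphism of $\M$.
\end{lem}

\begin{proof}
Elementary maps extend to algebraic closures, so assume $N=\acl(N)$. Given a tuple $x$, choose a finite $e$ with $s\subseteq e\subseteq N$ such that $\tp(x/e)$ is stationary and $x$ is independent from $N$ over $e$. Any $x'$ in $\M$ realizing $\tp(x/e)$ is conjugate to $x$ over $e$. Since $N$ is invariant, $x'$ is also independent from $N$ over $e$, so it realizes $\tp(x/N)$. Thus the formula isolating $\tp(x/e)$ isolates $\tp(x/N)$. So $\M$ is atomic over $N$, and back-and-forth applies.
\end{proof}

\section{Splitting over the ordered Boolean algebra}\label{splitting}

We begin with a known consequence of extreme amenability, which takes care of finite covers.

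\begin{lem}\label{compact}
Let $E\to\Gamma$ be a continuous surjective homomorphism of non-archimedean Polish groups with compact kernel $K$. If $\Gamma$ is extremely amenable, there is a continuous homomorphic section $\Gamma\to E$.
\end{lem}

\begin{proof}
View $E$ as a closed subgroup of $\Sym(\omega)$, and let $\Lambda$ be the compact space of linear orders on $\omega$. The orbits of $K$ on $\omega$ are finite, so $K$ acts freely on $\Lambda$. The group $\Gamma\cong E/K$ acts continuously on the compact Hausdorff space $\Lambda/K$, and so fixes the class of some order. The stabilizer of that order is a closed subgroup of $E$ mapping bijectively, hence homeomorphically, onto $\Gamma$.
\end{proof}

\begin{lem}\label{point}
There is $\xi\in X$ such that
\begin{enumerate}
\item $H_\xi$ is extremely amenable, and
\item for each finite subalgebra $A$ of $\B$, the orbits on $H\xi$ of the pointwise stabilizer of $A$ are the sets $H\xi\cap\alpha$, where $\alpha$ is an atom of $A$, and these sets are all nonempty.
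\end{enumerate}
\end{lem}

\begin{proof}
Consider finite naturally ordered Boolean algebras with a predicate for an arbitrary ultrafilter. Dually, these are pairs $(k,i)$ with $i<k$, and the morphisms are the rigid surjections preserving the marked point.

Given $(k,i)$, $(m,j)$ and $r$, take $n\ge k,m$ as in the Graham--Rothschild theorem, and consider $(n+1,n)$. Every rigid $f:n\to k$ gives a morphism $f^\frown i:(n+1,n)\to(k,i)$ by appending the letter $i$, and likewise for $(m,j)$. This proves joint embedding. Given an $r$-coloring of the morphisms $(n+1,n)\to(k,i)$, give $f$ the color of $f^\frown i$, and let $g:n\to m$ be homogeneous. For every morphism $e:(m,j)\to(k,i)$ we have $e\circ(g^\frown j)=(e\circ g)^\frown i$. So $g^\frown j$ is homogeneous, and the class has RP.

A hereditary class with RP and joint embedding has amalgamation \cite{ne05}. Since ultrafilters extend along embeddings, the Fra\"iss\'e limit has the form $(\B,\xi)$. This gives (1).

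Each $(A,\alpha)$ embeds in $(\B,\xi)$, and the embedding extends to an element of $H$, so $H\xi$ meets $\alpha$. If $h_1\xi,h_2\xi\in\alpha$, then $h_2^{-1}h_1$ restricts to an isomorphism $h_1^{-1}A\to h_2^{-1}A$ of substructures of $(\B,\xi)$. Extend it to $u\in H_\xi$. Then $h_2uh_1^{-1}$ fixes $A$ pointwise and takes $h_1\xi$ to $h_2\xi$.
\end{proof}

For the rest of this section fix a finite field $F$. Let $W=C(X,F)$ be the $H$-module of continuous functions $X\to F$. It has countably infinite dimension and finitely many $H$-orbits. The next proposition says that $W$ is injective. The proof is the usual one for coinduced modules, which Lemma \ref{point} makes available.

\begin{prop}\label{injective}
If $W$ is a submodule of an $H$-module $Q$ over $F$, there is an $H$-equivariant linear retraction $r:Q\to W$.
\end{prop}

\begin{proof}
The linear functionals on $Q$ that extend $w\mapsto w(\xi)$ form a nonempty compact subset of $F^Q$ on which $H_\xi$ acts continuously. Let $f$ be a fixed point. For $x\in Q$ define a function $r(x)$ on $H\xi$ by
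\[
r(x)(h\xi)=f(h^{-1}x).
\]
This is well defined because $f$ is $H_\xi$-invariant. The map $r$ is linear and equivariant. The pointwise stabilizer of some finite subalgebra $A$ fixes $x$, and hence $r(x)$. By Lemma \ref{point}(2), $r(x)$ is constant on each atom of $A$, and extends uniquely to an element of $W$. For $w\in W$ we have $r(w)(h\xi)=(h^{-1}w)(\xi)=w(h\xi)$, so $r(w)=w$.
\end{proof}

Let $O$ be an $H$-set, and let $F[O]$ be the vector space with basis $O$. We identify $W^O$ with $\Hom_F(F[O],W)$, so that $v(\rho)=\sum_a\rho_av_a$. The group $H$ acts on it by $(h\cdot v)(\rho)=h\,v(h^{-1}\rho)$. With $W$ discrete, $W^O\rtimes H$ is a non-archimedean Polish group. For a subspace $R$ of $F[O]$, put $R^\perp=\{v\in W^O: v(R)=0\}$.

\begin{thm}\label{split}
Let $E$ be a closed subgroup of $W^O\rtimes H$ that projects onto $H$. Let $K=E\cap W^O$ and
\[
R=\{\rho\in F[O] : \{v(\rho):v\in K\}\text{ is finite}\}.
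\]
If $R^\perp\subseteq K$, then there is $t\in W^O$ such that $(t-h\cdot t,\,h)\in E$ for all $h\in H$.
\end{thm}

\begin{proof}
Since $K$ is normal in $E$, it is $H$-invariant, and so $R$ is a submodule. Restriction to $R$ gives a continuous surjective homomorphism
\[
W^O\rtimes H\longrightarrow \Hom_F(R,W)\rtimes H
\]
with kernel $R^\perp\subseteq E$. So the image $\overline E$ of $E$ is closed, and $E$ is its full preimage. The kernel of $\overline E\to H$ is closed and takes finitely many values at each $\rho\in R$, so it is compact. Lemma \ref{compact} gives a continuous section $h\mapsto(c_h,h)\in\overline E$.

Make $W\oplus R$ into an $H$-module by setting
\[
h(w,\rho)=(hw+c_h(h\rho),\,h\rho).
\]
Stabilizers are open because the section is continuous. By Proposition \ref{injective} there is an equivariant retraction onto $W$. It has the form $(w,\rho)\mapsto w-t(\rho)$ with $t\in\Hom_F(R,W)$. Equivariance says that $c_h(h\rho)=t(h\rho)-h\,t(\rho)$, that is, $c_h=t-h\cdot t$. Extend $t$ linearly to $F[O]$ in any way. Then $(t-h\cdot t,h)$ maps into $\overline E$, so it lies in $E$.
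\end{proof}

\section{Interpreting $\omega$-stable structures}\label{interpreting}

In this section $\M$ is $\omega$-stable and $\aleph_0$-categorical, and $G=\Aut(\M)$. We build an action of $H$ on $\Meq$ one layer at a time. The following example shows what to expect from an affine layer.

\begin{ex}
The group $(\Z/4\Z)^{(\omega)}$ is isomorphic to $C(X,\Z/4\Z)$. The fibers of reduction modulo $2$ are affine spaces over $C(X,\F_2)$. The fiber over $a\in C(X,\F_2)$ has an origin $o_a$ definable in $\B$, the lift of $a$ with values $0$ and $1$. These origins satisfy $o_a+o_b=o_{a+b}+2o_{ab}$. The error term involves the meet $ab$, which is definable in the Boolean algebra though not in the vector space.
\end{ex}

\subsection{A tower of geometries}

We need the following version of the coordinatization in \cite{chl85,ch03}.

\begin{prop}\label{tower}
There is a chain $\acl(\emptyset)=N_0\subseteq\cdots\subseteq N_r=\Meq$ of $G$-invariant sets with
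\[
N_{i+1}=\acl\Big(N_i\cup\bigcup_{a\in O_i}J_a\Big),
\]
where $O_i\subseteq N_i$ is a $G$-orbit, $J_a$ is a geometry over $a$, and $gJ_a=J_{ga}$ for $g\in G$. The sets $J_a$ $(a\in O_i)$ are disjoint from each other and from $N_i$, and one of the following holds:
\begin{itemize}
\item[(M)] they are modular and pairwise orthogonal;
\item[(A)] they are affine, and their translation spaces $V_a$ are contained in $N_i$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $N=N_i$ has been built and $m\in\M\setminus N$. Choose $e\in N$ with $m$ independent from $N$ over $e$. Theorem \ref{chl}(1) gives a geometry $J$ over some $a\in N$ and a point $c\in J\cap\acl(em)$. Then $c\notin N$, so $U(m/Nc)<U(m/N)$. All points of $J$ are conjugate over $a$, so $J\cap N=\emptyset$. We show that at most two steps produce a set containing $J$. This suffices, because the sum of the ranks $U(m/N)$, over representatives $m$ of the finitely many $G$-orbits on $\M$, then drops.

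Suppose first that $J$ is modular. On the disjoint union of the conjugates $J_{a'}$ of $J=J_a$, interalgebraicity over $N$ is a $G$-invariant equivalence relation, so it is $0$-definable. By Theorem \ref{chl}(3), each $J_{a'}$ maps injectively to the quotient, and $J_a,J_{a'}$ are modular geometries over $aa'$. If they are nonorthogonal, they have the same image by Theorem \ref{chl}(4). Otherwise their images are disjoint. Let $b\in\dcl(a)$ be the canonical parameter of the image $\overline J$ of $J$. Then $\overline J$ is a geometry over $b$, its distinct conjugates are disjoint and orthogonal, and it is in $a$-definable bijection with $J$.

To see that this is a step of kind (M), suppose that $\overline J$ is affine. Transport a nonzero translation $\tau$ to $J$. Since $U(\tau/a)\le1$, the set $J\cap\acl(a\tau)$ has at most one point. It is $\tau$-invariant, so it is empty. By Theorem \ref{chl}(3), $\tau$ commutes with $\Gamma(J)$. This is impossible, as $\Gamma(J)$ is $2$-transitive.

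Now suppose that $J$ is affine with translation space $V$. If $V\not\subseteq N$, then $\PP(V)$ is a modular geometry disjoint from $N$, and a step of kind (M) produces a set containing $V$. Either this set contains $J$, or it is disjoint from $J$ and we adjoin the conjugates of $\{a\}\times J$ in a step of kind (A). If $V\subseteq N$, only the latter step is needed.
\end{proof}

\begin{dfn}
An action of $H$ on a $G$-invariant set $N\subseteq\Meq$ is \emph{admissible} if it is by elementary permutations, has open stabilizers, and has finitely many orbits on each $G$-orbit in $N$.
\end{dfn}

If $N$ is algebraically closed and $a\in N$, then under an admissible action $H_a$ has finite orbits on $\acl(a)$. By Observation \ref{connected}, it fixes $\acl(a)$ pointwise.

\begin{lem}\label{aclstep}
An admissible action on $N$ extends to an admissible action on $\acl(N)$.
\end{lem}

\begin{proof}
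The pairs $(h,\sigma)$, where $\sigma$ is an elementary permutation of $\acl(N)$ that agrees with $h$ on $N$, form a closed subgroup of $H\times\Sym(\acl(N))$. It projects onto $H$ with compact kernel, so Lemma \ref{compact} gives an extension with open stabilizers. Each $G$-orbit in $\acl(N)$ is algebraic over a single $G$-orbit of tuples from $N$. The latter contains finitely many $H$-orbits, and hence so does the former.
\end{proof}

We start from the trivial action on $N_0$. By Lemma \ref{aclstep}, it is enough at each step to extend the action from $N_i$ to $N_i\cup\bigcup_aJ_a$.

\subsection{Modular steps}

For a step of kind (M), define an $H$-set $Z$ and a group $\Gamma$ as follows. If the geometries are degenerate, $Z$ is the underlying set of $\B$ and $\Gamma=\Sym(Z)$. If they are projective over $F$, put $W=C(X,F)$, $Z=\PP(W)$ and $\Gamma=\PGL(W)$. In both cases $H$ acts on $Z$ by elements of $\Gamma$, with finitely many orbits.

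\begin{lem}\label{modstep}
Suppose that step $i$ is of kind (M), and that $H$ acts admissibly on $N_i$. There are bijections $\iota_a:Z\to J_a$ $(a\in O_i)$ carrying $\Gamma$ to $\Gamma(J_a)$ such that
\begin{equation}\label{standard}
h\,\iota_a(z)=\iota_{ha}(hz)
\end{equation}
defines an admissible extension of the action to $N_i\cup\bigcup_aJ_a$.
\end{lem}

\begin{proof}
By Observation \ref{orth} and Theorem \ref{chl}(3), each element of $\Gamma(J_a)$ is elementary over $N_i\cup\bigcup_{a'\ne a}J_{a'}$. Composing such maps and passing to limits, we see that every element of $\prod_a\Gamma(J_a)$ is elementary over $N_i$.

For $h\in H$, use Lemma \ref{extend} to choose $\sigma_h\in G$ that agrees with $h$ on $N_i$. In each $H$-orbit in $O_i$ choose a point $a_0$ and a bijection $\iota:Z\to J_{a_0}$ carrying $\Gamma$ to $\Gamma(J_{a_0})$. For $a$ in this orbit choose $u(a)\in H$ with $u(a)a_0=a$, and put $\iota_a=\sigma_{u(a)}\iota$.

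The automorphism $\sigma_{u(ha)}^{-1}\sigma_h\sigma_{u(a)}$ agrees on $N_i$ with an element of $H_{a_0}$, so it fixes $\acl(a_0)$ pointwise. Therefore $\iota_{ha}^{-1}\sigma_h\iota_a\in\Gamma$. So the permutation defined by \eqref{standard} differs from $\sigma_h$ by an element of $\prod_a\Gamma(J_a)$, and is elementary. As an $H$-set, $\bigcup_aJ_a$ is isomorphic to $O_i\times Z$, so the action is admissible.
\end{proof}

\subsection{Affine steps}

Suppose that step $i$ is of kind (A). Assume that $H$ acts admissibly on $N=N_i$, and that \eqref{standard} holds at all earlier steps of kind (M). Write $O=O_i$. We first identify the translation spaces. Below, $[w]$ is the projective point spanned by $w$.

\begin{lem}\label{identify}
There are a step $j<i$ of kind (M), with projective geometries $J_b=\iota_b(\PP(W))$ where $W=C(X,F)$, a $0$-definable map $a\mapsto b(a)$ from $O$ to $O_j$, and semilinear surjections $\pi_a:W\to V_a$, such that
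\begin{enumerate}
\item $\iota_{b(a)}(\PP(\ker\pi_a))=J_{b(a)}\cap\acl(a)$;
\item if $\pi_aw\ne0$, then $[\pi_aw]$ and $\iota_{b(a)}[w]$ are interalgebraic over $a$;
\item $\pi_{ha}(hw)=h\,\pi_a(w)$ for all $h\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $a\in O$ and a nonzero $x\in V_a$. Then $x\in N\setminus\acl(a)$. There are $c_1,\ldots,c_n$ with $x\in\acl(c_1\ldots c_n)$, where each $c_k$ lies in a geometry of an earlier step whose parameter is in $\acl(c_1\ldots c_{k-1})$. Taking the least $k$ with $x\in\acl(ac_1\ldots c_k)$ shows that $V_a$ is nonorthogonal to a geometry of an earlier step. If that geometry is affine, pass to its translation space and repeat. We reach a step $j$ of kind (M) and $b\in O_j$ with $J_b$ nonorthogonal to $V_a$. By pairwise orthogonality, $b$ is unique in $O_j$. So $b\in\dcl(a)$, and conjugation gives the map $a\mapsto b(a)$.

By Theorem \ref{chl}(3), the quotient of $J_b\setminus\acl(a)$ by interalgebraicity over $a$ is a modular geometry over $a$ of the same kind as $J_b$. By Theorem \ref{chl}(4), interalgebraicity over $a$ is a bijection from this quotient to $\PP(V_a)$, and this bijection preserves spans. Thus $J_b$ is projective, and the quotient is $\PP(W/W_a)$, where $W_a$ is the finite subspace corresponding to $J_b\cap\acl(a)$. The fundamental theorem of projective geometry gives a semilinear surjection $\pi_a:W\to V_a$ with kernel $W_a$ satisfying (2).

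The group $H_a$ fixes $b$ and acts on $J_b$ as it does on $\PP(W)$. It acts linearly on $V_a$, since it fixes $\acl(a)$, and it preserves interalgebraicity over $a$. So for $h\in H_a$ we have $h^{-1}\pi_ah=\chi(h)\pi_a$ for a nonzero scalar $\chi(h)$. The map $\chi$ is a continuous homomorphism to a finite group, so it is trivial by Observation \ref{connected}. We may therefore choose $\pi_a$ for one $a$ in each $H$-orbit and define the others by (3). Properties (1) and (2) are preserved, because the action is elementary.
\end{proof}

We identify the scalar field of $V_a$ with $F$ so that $\pi_a$ is linear. Let $\pi:W^O\to\prod_aV_a$ be the product of the $\pi_a$. It is a continuous $H$-equivariant surjection. Let $K_0$ be the group of those $v\in\prod_aV_a$ for which translating each $J_a$ by $v_a$ is elementary over $N$. This group is closed and $G$-invariant. Put $K=\pi^{-1}(K_0)$.

\begin{lem}\label{linear}
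Let $R$ be defined from $K$ as in Theorem \ref{split}. Then $R^\perp\subseteq K$.
\end{lem}

\begin{proof}
Fix a finite $s\subseteq O$, and let $K_s\le W^s$ be the projection of $K$. Since $K$ is closed, it suffices to show that the projection of $R^\perp$ lies in $K_s$. For $b\in b(s)$, put $s_b=\{a\in s:b(a)=b\}$, and let $U_b$ be the finite subspace of $W$ corresponding to $J_b\cap\acl(s)$. For $a\in s_b$ we have $\ker\pi_a\subseteq U_b$.

Let $\lambda$ be a linear functional on $W$ that vanishes on $U_b$, and let $w\in\ker\lambda$. Consider the transvection $g(y)=y+\lambda(y)w$. We claim that $K_s$ is preserved by applying $g$ in the coordinates from $s_b$ and the identity in the others.

By Observation \ref{orth}, Theorem \ref{chl}(3) and Lemma \ref{extend}, there is $\sigma\in G$ that acts as $g$ on $J_b$ and fixes pointwise both $\acl(s)$ and the sets $J_{b'}$ for $b'\in b(s)\setminus\{b\}$. By Lemma \ref{identify}(2), $\sigma$ acts on $V_a$ as a scalar multiple of the map induced by $g$ if $a\in s_b$, and as a scalar if $a\in s\setminus s_b$. Let $F$ have $q$ elements and characteristic $p$, and replace $\sigma$ by $\sigma^{(q-1)^2}$. The scalars become $1$. The map $g$ is unchanged, since $g^p=1$ and $(q-1)^2\equiv1\pmod p$. As $\sigma$ preserves $K_0$, the claim follows.

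For $x\in K_s$, $b\in b(s)$ and $\lambda$ vanishing on $U_b$, define $\ell=\ell(x,b,\lambda)\in F^s$ by
\[
\ell_a=\lambda(x_a)\quad(a\in s_b),\qquad \ell_a=0\quad(a\notin s_b).
\]
Let $L\le F^s$ be the span of all these vectors. If $w$ lies outside the span of $U_b$ and the $x_a$, we can alter $\lambda$ so that $\lambda(w)=0$ without changing it on that span. Applying the claim to $x$ and subtracting $x$ gives $(\ell_aw)_{a\in s}\in K_s$. Such vectors $w$ generate the additive group of $W$. Hence $W\otimes_FL\subseteq K_s$.

Now let $\rho\in F[s]$ annihilate $L$, and let $x\in K_s$. For each $b$, the vector $\sum_{a\in s_b}\rho_ax_a$ is killed by every $\lambda$ that vanishes on $U_b$, so it lies in $U_b$. Thus $x(\rho)$ lies in the finite set $\sum_bU_b$, and $\rho\in R$. It follows that the projection of any element of $R^\perp$ is killed by the annihilator of $L$. So it belongs to $W\otimes_FL$, and hence to $K_s$.
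\end{proof}

\begin{lem}\label{affstep}
The action on $N$ extends admissibly to $N\cup\bigcup_{a\in O}J_a$.
\end{lem}

\begin{proof}
Choose arbitrary points $o_a\in J_a$. Let $(v,h)\in(\prod_aV_a)\rtimes H$ act as $h$ on $N$, and on the affine spaces by
\[
o_a+u\longmapsto o_{ha}+hu+v_{ha}\qquad(u\in V_a).
\]
The elements that act by elementary permutations form a closed subgroup $E_0$, and $E_0\cap\prod_aV_a=K_0$. By Lemma \ref{extend}, each $h\in H$ extends from $N$ to an automorphism of $\M$. That automorphism respects the translation actions, so it has the displayed form. Thus $E_0$ projects onto $H$.

By Lemma \ref{linear}, the preimage of $E_0$ in $W^O\rtimes H$ satisfies the hypotheses of Theorem \ref{split}. Let $t$ be given by that theorem, and put $o'_a=o_a+\pi_a(t_a)$. The element $(\pi t-h\cdot\pi t,\,h)$ of $E_0$ acts by
\[
o'_a+u\longmapsto o'_{ha}+hu.
\]
This defines an action of $H$ by elementary permutations. As an $H$-set, $\bigcup_aJ_a$ is isomorphic to the $0$-definable subset $\{(a,u):a\in O,\ u\in V_a\}$ of $N$, so the action is admissible.
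\end{proof}

\subsection{The Ramsey theorem}

\begin{thm}\label{forward}
Every $\omega$-stable $\aleph_0$-categorical structure is interpretable in $\B$.
\end{thm}

\begin{proof}
Apply Lemmas \ref{aclstep}, \ref{modstep} and \ref{affstep} along the tower of Proposition \ref{tower}. This gives an admissible action on $\Meq$, whose restriction to $\M$ satisfies the condition in Proposition \ref{az}.
\end{proof}

\begin{cor}\label{ramsey}
Let $\M$ be $\omega$-stable and $\aleph_0$-categorical.
\begin{enumerate}
\item $\M$ has finite Ramsey degrees. For some $k$ depending only on $\M$, one may take $d=3\cdot(2^{kn})!$ in Definition \ref{degrees}.
\item $\M$ has an ordered, homogeneous, $\aleph_0$-categorical expansion $\M^*$ whose age has RP.
\item The universal minimal flow of $\Aut(\M)$ is metrizable.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\M$ be interpreted on a subset of $\B^k$. Given a finite coloring $c$ of $\M^n$, the closure of its $H$-orbit contains an $H$-invariant coloring. So for every finite $S$ there is $h\in H$ such that, on $(hS)^n$, the color of a tuple depends only on its $H$-orbit. An orbit on $\B^{kn}$ is determined by a list of distinct elements of $\{0,1\}^{kn}$, and there are at most $3\cdot(2^{kn})!$ such lists. This proves (1), and (3) follows from Theorem \ref{kpt}.

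Let $\M^*$ be the expansion of $\M$ by all $H$-invariant relations. By extreme amenability, one of these is a linear order. The structure $\M^*$ is homogeneous and $\aleph_0$-categorical. The image of $H$ is dense in $\Aut(\M^*)$, so this group is extremely amenable.
\end{proof}

\begin{rmk}
The passage from an interpretation to a Ramsey expansion is well known; see \cite[Proposition 3.8]{bo15} and the discussion in \cite[Section 7]{bs22}. By Scow's Dictionary Theorem, as stated in \cite{bs22}, item (2) implies that $\M^*$-indexed indiscernibles have the modeling property.
\end{rmk}

\section{Stable structures interpretable in the Boolean algebra}\label{converse}

A \emph{pseudoplane} is a nonempty bipartite graph in which every vertex has infinitely many neighbors and any two distinct vertices have finitely many common neighbors. Lachlan \cite{la74} proved that a stable $\aleph_0$-categorical structure that is not $\omega$-stable interprets a pseudoplane, possibly with parameters.

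\begin{prop}\label{pseudo}
No pseudoplane is interpretable in $\B$, even with parameters.
\end{prop}

\begin{proof}
Suppose there is one. Taking the disjoint union of its conjugates, we may assume that it is $0$-definable in $\B^{\mathrm{eq}}$. Choose a vertex $a$ for which $\acl(a)$ contains as many vertices as possible, and a neighbor $b\notin\acl(a)$. By maximality, $a\notin\acl(b)$. Choose a finite subalgebra $D$ with $a,b\in\dcl(D)$, and say it has $k$ atoms.

Finitely many embeddings $D\to\B$ can be represented by rigid words of a common length over the alphabet $k$. The $H$-orbit of a pair $(w,w')$ is determined by its \emph{pattern}, the list of the pairs $(w(t),w'(t))$ in order of first occurrence. For $c\in\{a,b\}$, write $w\sim_cw'$ if the two embeddings send $c$ to the same element. This relation depends only on the pattern.

A \emph{move of type $(\ell,i,j)$}, where $i<j\le\ell$, is a pair of rigid words that differ at just one position, have the letters $i$ and $j$ there, and have exactly $\ell$ distinct letters before it. The type determines the pattern. We say that it \emph{preserves $c$} if such pairs are $\sim_c$-equivalent.

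\smallskip
\noindent\emph{Claim 1. Suppose $w\sim_cw'$. Let their first difference be at $t$, with $w(t)=i<j=w'(t)$, and with $\ell$ distinct letters before $t$. Then $(\ell,i,j)$ preserves $c$.}

The letter $i$ occurs before $t$, since $j\le\ell$. Insert a new position immediately before $t$. Obtain $u$ and $u'$ by putting $i$ there in $w$ and $w'$, and obtain $u''$ by putting $j$ there in $w'$. Both $(u,u')$ and $(u,u'')$ have the pattern of $(w,w')$. So $u'\sim_cu''$, and this pair is a move of the required type.

\smallskip
\noindent\emph{Claim 2. If $(\ell,i,j)$ preserves $c$ and $\ell<\ell'\le k$, then $(\ell',i,j)$ preserves $c$.}

Take a rigid word $w$ with the letter $i$ at positions $t<t'$, preceded by $\ell$ and $\ell'$ distinct letters respectively. Obtain $w_1$ by changing position $t$ to $j$, and $w_2$ by changing both positions. The pairs $(w,w_1)$ and $(w,w_2)$ have the same pattern, so $w_1\sim_cw_2$, as required.

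\smallskip
In Claim 1, changing $w(t)$ to $j$ gives a rigid word that is $\sim_c$-equivalent to $w$ and shares a longer prefix with $w'$. By induction, $\sim_c$ is generated by the moves that preserve $c$. Since $a\notin\dcl(b)$, some type $\mu=(\ell,i,j)$ preserves $b$ but not $a$. Likewise some type $\nu=(\ell',i',j')$ preserves $a$ but not $b$.

Start with the word $01\ldots(k-1)$. Insert one letter $i$ after its first $\ell$ letters, and $n$ letters $i'$ after its first $\ell'$ original letters. For $s\in\{0,1\}$ and $0\le r\le n$, obtain the rigid word $w_{s,r}$ by changing the inserted $i$ to $j$ if $s=1$, and changing the $r$th inserted $i'$ to $j'$ if $r>0$. By Claim 2, $w_{s,r}$ sends $(a,b)$ to an edge $(a_s,b_r)$, where $a_s$ depends only on $s$ and $b_r$ only on $r$. We have $a_0\ne a_1$ because $\mu$ does not preserve $a$. The $b_r$ are distinct by Claim 1 applied to the words $w_{0,r}$, because $\nu$ does not preserve $b$.

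So the number of common neighbors of two distinct vertices is unbounded. By $\aleph_0$-categoricity it is infinite for some pair, a contradiction.
\end{proof}

\begin{thm}\label{main}
A countable structure is $\omega$-stable and $\aleph_0$-categorical if and only if it is stable and interpretable in $\B$.
\end{thm}

\begin{proof}
One direction is Theorem \ref{forward}. Conversely, a structure interpretable in $\B$ is $\aleph_0$-categorical, and it interprets no pseudoplane by Proposition \ref{pseudo}. If it is stable, then it is $\omega$-stable by Lachlan's theorem.
\end{proof}

\section{Forms and smoothly approximable structures}\label{forms}

Ivanov and Jaffrennou asked whether the infinite-dimensional symplectic, orthogonal and unitary spaces over finite fields have finite Ramsey degrees (see \cite{bhjn26}). Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{bhjn26} proved that symplectic spaces and bilinear pairings over $\F_2$ do not, and they report a related example in odd characteristic. The idea of coloring a pair of vectors by statistics of their coordinates in an auxiliary basis is theirs. A truncated exponential gives a short argument in every characteristic.

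\begin{prop}\label{bilinear}
Let $V,V'$ be countable vector spaces over $\F_p$, and let $\beta:V\times V'\to\F_p$ be a bilinear form of infinite rank. Suppose that an extremely amenable group $\Gamma$ acts linearly on $V$ and $V'$ with open stabilizers, and preserves $\beta$. Then $\Gamma$ has infinitely many orbits on $V\times V'$.
\end{prop}

\begin{proof}
A \emph{dual system of length $m$} consists of $v_1,\ldots,v_m\in V$ and $w_1,\ldots,w_m\in V'$ with $\beta(v_j,w_l)=\delta_{jl}$. Such systems exist for every $m$. Let $Y$ be the set of sequences $(P_k)_{k\ge1}$ of functions $V\times V'\to\F_p$ such that, for every $m\ge1$ and every dual system of length $m$, the sum
\[
\sum_{x,y\in\F_p^m}P_k\Big(\sum_jx_jv_j,\ \sum_jy_jw_j\Big)
\]
is zero for $k<m(p-1)$ and nonzero for $k=m(p-1)$. The set $Y$ is compact, and $\Gamma$ acts on it continuously. We show that it is nonempty.

Let $(e_i)$ be a basis of $V$ with coordinate functionals $a_i$, and put $b_i=\beta(e_i,\cdot)$. Put $\varepsilon(z)=\sum_{j<p}z^j/j!$. Let $P_k(v,w)$ be the coefficient of $T^k$ in
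\[
\prod_i\varepsilon\big(a_i(v)b_i(w)T\big).
\]
On the spans of a dual system, the $a_i$ become linear forms in $x$, almost all zero, and the $b_i$ become linear forms in $y$. They satisfy $\sum_ia_i\otimes b_i=\sum_jx_j\otimes y_j$. The function $P_k$ is given there by the homogeneous part of degree $2k$ of $\prod_i\varepsilon(a_ib_i)$.

Work modulo the ideal $(x_1^p,\ldots,x_m^p,y_1^p,\ldots,y_m^p)$. Every linear form then has $p$th power zero. Hence $\varepsilon((a+a')b)=\varepsilon(ab)\varepsilon(a'b)$, and symmetrically in $b$. So $(a,b)\mapsto\varepsilon(ab)$ factors through the tensor product, and
\[
\prod_i\varepsilon(a_ib_i)\equiv\prod_{j=1}^m\varepsilon(x_jy_j).
\]
In particular, the coefficient of $\prod_j(x_jy_j)^{p-1}$ in $P_{m(p-1)}$ is $((p-1)!)^{-m}\ne0$. A monomial has nonzero sum over $\F_p^{2m}$ exactly when all its exponents are positive multiples of $p-1$. In degree at most $2m(p-1)$, the only such monomial is $\prod_j(x_jy_j)^{p-1}$. Thus $(P_k)\in Y$.

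Now take a $\Gamma$-fixed point of $Y$. Its terms $P_{m(p-1)}$, for $m\ge1$, are pairwise distinct $\Gamma$-invariant functions $V\times V'\to\F_p$. So there are infinitely many orbits.
\end{proof}

An $\aleph_0$-categorical structure is \emph{smoothly approximable} if it is the union of a chain of finite subsets $S$ such that tuples from $S$ with the same type are conjugate under the setwise stabilizer of $S$. Every $\omega$-stable $\aleph_0$-categorical structure is of this kind \cite{chl85}. Cherlin and Hrushovski \cite{ch03} proved that smoothly approximable structures are coordinatized by Lie geometries. If only pure sets and pure vector spaces are involved, the coordinatizing sets are strongly minimal and the structure is $\omega$-stable. Each of the other Lie geometries carries a form. This gives the following statement.

\begin{thm}[\cite{ch03}]\label{lie}
A smoothly approximable structure that is not $\omega$-stable interprets, over a finite tuple, projective spaces $\PP(V)$ and $\PP(V')$ together with the relation $\beta(v,w)=0$. Here $V$ and $V'$ are infinite-dimensional spaces over a finite field, possibly equal, and $\beta$ is a nondegenerate bilinear or sesquilinear pairing.
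\end{thm}

\begin{thm}\label{dichotomy}
For a smoothly approximable structure $\M$ the following are equivalent.
\begin{enumerate}
\item $\M$ is stable.
\item $\M$ is interpretable in $\B$.
\item $\M$ has finite Ramsey degrees.
\item The universal minimal flow of $\Aut(\M)$ is metrizable.
\end{enumerate}
\end{thm}

\begin{proof}
The relation in Theorem \ref{lie} has the independence property. So (1) implies that $\M$ is $\omega$-stable, and (2) follows by Theorem \ref{forward}. The proof of Corollary \ref{ramsey} shows that (2) implies (3). Items (3) and (4) are equivalent by Theorem \ref{kpt}.

Suppose that (3) holds and (1) fails. Let $\Gamma$ be the automorphism group of an expansion as in Theorem \ref{kpt}(2), with the parameters from Theorem \ref{lie} named. Naming finitely many constants preserves extreme amenability \cite{bpt13}. So $\Gamma$ is extremely amenable, and it has finitely many orbits on $\PP(V)\times\PP(V')$.

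The triples $(\gamma,g,g')$, where $g$ and $g'$ are semilinear bijections of $V$ and $V'$ inducing the action of $\gamma\in\Gamma$, form a non-archimedean Polish group that maps onto $\Gamma$ with finite kernel. By Lemma \ref{compact}, the action lifts continuously to $V$ and $V'$. It still has finitely many orbits on $V\times V'$. Since $\Gamma$ has no nontrivial finite continuous quotient, the lifted action is linear. Each element preserves the zero set of $\beta$, so it multiplies $\beta$ by a scalar. For the same reason this scalar is $1$. Proposition \ref{bilinear}, applied to the trace of $\beta$ to the prime field, now gives a contradiction.
\end{proof}

\section{Concluding Remarks}\label{conclusion}

Theorem \ref{main} is the counterpart, for arbitrary geometries, of Lachlan's theorem on the stable structures interpretable in $(\Q,<)$. The Graham--Rothschild theorem is used in two ways: first to construct the interpretation, and then to transfer Ramsey degrees along it.

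By \cite{ehn19}, $\omega$-stability cannot be weakened to stability in Corollary \ref{ramsey}. Proposition \ref{pseudo} shows that interpretation in $\B$ reaches no further stable examples. We do not know whether any exist.

\begin{qu}
Is every stable $\aleph_0$-categorical structure with finite Ramsey degrees $\omega$-stable?
\end{qu}

The expansion $\M^*$ retains Boolean operations that may not be needed, and the bound in Corollary \ref{ramsey}(1) is doubly exponential. For a vector space over a finite field the degrees are at most $2^{O(n^2)}$.

\begin{qu}
For a totally categorical structure, can one always take $d=2^{n^{O(1)}}$ in Definition \ref{degrees} if the number of $n$-types is at most $2^{n^{O(1)}}$?
\end{qu}

\end{document}
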